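\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[all]{xy}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\rmS}{\mathrm{S}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmP}{\mathrm{P}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BSO}{\mathrm{BSO}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mono}{Mono}
\DeclareMathOperator{\Th}{Th}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\title{Spaces of knotted manifolds and exotic smooth structures}
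\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Arone and Szymik showed that the homotopy $(2n-7)$--type of the space of knotted circles in a closed $n$--manifold $N$ is independent of the smooth structure on $N$. We study $\Emb(M,N)$ for an arbitrary closed connected source $M$, and in all degrees. For large $n$, all homotopy groups at a null-homotopic embedding are independent of the smooth structure once $2$ is inverted. If $N$ is stably parallelizable, so is the loop space. The homotopy type itself is independent of the smooth structure if $M$ is the circle, and for no other $M$ of positive dimension, with the possible exception of non-orientable surfaces. In the other cases the range of independence is $2n$ up to an additive constant, for infinitely many $n$. For instance, every large odd dimension $n$ contains two homeomorphic $6$--connected closed manifolds whose spaces of knotted $2$--spheres have equivalent loop spaces but different $(2n+4)$--types.
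\end{abstract}

Can a space of smooth embeddings $\Emb(M,N)$ tell apart two smooth structures on the target $N$? Viro raised this question for circles in $4$--manifolds~\cite{Viro}. Arone and Szymik proved that the $(2n-7)$--type of $\Emb(\rmS^1,N)$ cannot, where $n$ is the dimension of $N$~\cite[Thm.~A]{AS}. Here the $t$--type of a space is the weak homotopy type of its $t$--th Postnikov truncation. We ask what becomes of their theorem when the circle is replaced by an arbitrary manifold and the bound on the degree is dropped.

Throughout, $M$ is a closed connected smooth manifold of dimension $m\geqslant1$, and $N$ is a closed manifold of dimension $n\geqslant2m+3$. Let $\rho(M,n)\leqslant\infty$ be the supremum of those $t$ for which the $t$--type of $\Emb(M,N)$ is independent of the smooth structure for all such $N$. Thus Arone and Szymik show $\rho(\rmS^1,n)\geqslant2n-7$.

\begin{letterthm}\label{A}
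Suppose that $M$ is not a non-orientable surface. Then the weak homotopy type of $\Emb(M,N)$ is independent of the smooth structure, for all $N$ of large dimension, if and only if $M$ is the circle. For the circle it is independent whenever $n\geqslant5$. For $m\geqslant2$ there is a constant $c$, depending only on $m$, such that
\[
2n-3m-4\leqslant\rho(M,n)<2n+c
\]
for infinitely many $n$.
\end{letterthm}

This combines Corollary~\ref{cor:range}, Theorem~\ref{thm:circle} and Theorem~\ref{C} below. The lower bound is a direct consequence of Lashof's smoothing theory~\cite{Lashof}. The upper bound shows that it is optimal up to an additive constant.

Homotopy groups behave much better than homotopy types. Two smooth structures $N_0$ and $N_1$ on $N$ have a difference class $\delta\in[N,\Top/\rmO]$. By general position, the components of both spaces $\Emb(M,N_i)$ are indexed by $[M,N]$. We write $\Emb(M,N_i)_f$ for the component that belongs to a map $f$.

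\begin{letterthm}\label{B}
Let $n\geqslant4m+2$, and let $f\colon M\to N$ satisfy $f^*\delta=0$. Then
\[
\pi_t\Emb(M,N_0)_f\otimes\Z[\tfrac12]\cong\pi_t\Emb(M,N_1)_f\otimes\Z[\tfrac12]\qquad\text{for all }t\geqslant2.
\]
If $\tau N_0\oplus\R$ has $2m+1$ linearly independent sections, for example if $N_0$ is stably parallelizable, then the spaces $\Omega\Emb(M,N_0)_f$ and $\Omega\Emb(M,N_1)_f$ are weakly equivalent.
\end{letterthm}

The condition on $f$ holds if $f$ is null-homotopic. It holds for every $f$ if $m\leqslant2$, because $\Top/\rmO$ is $2$--connected. The examples behind Theorem~\ref{A} show that the equivalence in Theorem~\ref{B} cannot be delooped.

\begin{letterthm}\label{C}
For every $m\geqslant2$ there is a constant $c$ with the following property. Let $n$ be sufficiently large, and assume one of the following:
\begin{enumerate}
\item $m\geqslant6$, or $m\geqslant3$ and $M$ is orientable;
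\item $n$ is odd, and $M$ is an orientable surface or $m\in\{3,5\}$;
\item $n\equiv1\bmod14$ and $m=4$.
\end{enumerate}
Then there are homeomorphic $6$--connected closed smooth $n$--manifolds $N_0$ and $N_1$ such that $\Emb(M,N_0)$ and $\Emb(M,N_1)$ are simply-connected, have weakly equivalent loop spaces, and have different $(2n+c)$--types. For $m\leqslant3$ one can take $c=4$.
\end{letterthm}

Besides~\cite{AS}, the closest earlier work is that of Knudsen and Kupers~\cite{KK}. They prove that homeomorphic simply-connected compact $4$--manifolds have equivalent spaces of knots and links, by showing that embedding calculus sees a smooth structure only through the vector bundle structure that it puts on the topological tangent bundle. Our positive results start from the same principle, in Lashof's form. We add nothing in dimension four. Knudsen and Kupers also show that embedding calculus detects some exotic spheres, in codimension zero. In Theorem~\ref{C}, by contrast, the source is fixed and the codimension is arbitrarily large.

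Our manifolds come from Milnor's examples of torsion Pontryagin classes that are not topologically invariant~\cite{Milnor}. Such a class forces a Whitehead product in the embedding space to be non-zero. For spaces of frames, this phenomenon is a relative of Bott's calculation of Samelson products in the classical groups~\cite{Bott}. A surface has too few tangent vectors for an argument with frames, and we use products in the cohomology of its exterior instead, an idea that goes back to Massey~\cite{Massey}. A counting argument then converts the Whitehead product into an invariant of the abstract homotopy type.

The paper is organized as follows. Section~\ref{sec:top} recalls smoothing theory for embeddings and treats the circle. Section~\ref{sec:loops} proves Theorem~\ref{B}. Section~\ref{sec:manifolds} constructs the exotic manifolds, and Section~\ref{sec:euler} contains the main calculation. Section~\ref{sec:detect} deduces Theorem~\ref{C} and lists the cases that remain open.

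\section{Topological embeddings}\label{sec:top}

In this section we isolate the part of an embedding space that can depend on the smooth structure of the target.

\begin{notation}
Put $q=n-m$. Let $\Top(n)$ be the group of homeomorphisms of $\R^n$ that fix the origin, and let $\Top(n,m)$ be the subgroup that fixes $\R^m$ pointwise. These groups, their quotients, and the space $\Emb^t(M,N)$ of locally flat embeddings are understood simplicially. Write
\[
V_{n,m}=\rmO(n)/\rmO(q),\qquad V^t_{n,m}=\Top(n)/\Top(n,m).
\]
For a vector bundle $\xi$ of rank $n$ over a space $Z$, let $V(\xi)\to M\times Z$ be the bundle with fiber $V_{n,m}$ associated with $\tau M$ and $\xi$. Let $\Mono(\xi)$ be the space of sections of $V(\xi)\to M$. It models the space of bundle monomorphisms $\tau M\to\xi$. For a topological $\R^n$--bundle we define $V^t(\xi)$ and $\Mono^t(\xi)$ in the same way. Both section spaces fiber over $\Map(M,Z)$, compatibly with pullback in $Z$. We identify microbundles with $\R^n$--bundles~\cite{Kister}.
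\end{notation}

\begin{theorem}[Lashof]\label{thm:Lashof}
For smooth $N$, there is a homotopy pullback square
\[
\xymatrix{
\Emb(M,N)\ar[r]\ar[d]&\Mono(\tau N)\ar[d]\\
\Emb^t(M,N)\ar[r]&\Mono^t(\tau N)
}
\]
whose bottom row depends only on the topological manifold $N$. The map $V_{n,m}\to V^t_{n,m}$ is $(2q-3)$--connected.
\end{theorem}

For the square see~\cite[Thm.~A]{Lashof} and the account in~\cite[\S7]{ST}. The connectivity follows by comparison with $\mathrm G(n)/\mathrm G(q)$, where $\mathrm G(n)$ is the monoid of self-equivalences of $\rmS^{n-1}$. The map to this space from $V_{n,m}$ is $(2q-3)$--connected~\cite{Haefliger}, and the map from $V^t_{n,m}$ is $(2n-m-3)$--connected by~\cite[Prop.~(t/pl)]{Lashof} and~\cite[Thm.~5.1]{Millett}.

\begin{corollary}\label{cor:range}
The map $\Emb(M,N)\to\Emb^t(M,N)$ is $(2n-3m-3)$--connected. Hence $\rho(M,n)\geqslant2n-3m-4$.
\end{corollary}

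\begin{proof}
Its homotopy fibers are spaces of sections, over $M$, of fibrations with $(2q-4)$--connected fibers.
\end{proof}

For the circle, we can remove the bound by reducing the structure group. Let $H$ be the homeomorphism group of $\rmS^{n-1}$. Radial extension gives inclusions $\rmO(n)\subset H\subset\Top(n)$. Let $H'\subset H$ be the subgroup that fixes both poles $\pm e_1$. Then $H/H'$ is the space of ordered pairs of distinct points of $\rmS^{n-1}$, so that
\begin{equation}\label{eq:poles}
\rmO(n)/\rmO(n-1)\longrightarrow H/H'
\end{equation}
is an equivalence. The next lemma is a version of the classical comparison between sphere bundles and Euclidean bundles; compare~\cite{Stern}.

\begin{lemma}\label{lem:cone}
For $n\geqslant5$, the map $H/\rmO(n)\to\Top(n)/\rmO(n)$ is $n$--connected.
\end{lemma}

\begin{proof}
By~\eqref{eq:poles}, we may replace the source by $H'/\rmO(n-1)$. Stereographic projection identifies $H'$ with $\Top(n-1)$. The radial extension of $\gamma\in H'$ fixes the first axis pointwise. Conjugation by translations along this axis therefore deforms its germ at $0$ into its germ at $e_1$. In the coordinates given by the logarithm of the radius and stereographic projection, the latter germ is $\mathrm{id}_\R\times\gamma$. This change of coordinates is $\rmO(n-1)$--equivariantly isotopic to the identity, by linearization. These deformations pass through homomorphisms and are constant on $\rmO(n-1)$. Passage to germs is an equivalence~\cite{Kister}, so our map is homotopic to the stabilization map
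\[
\Top(n-1)/\rmO(n-1)\longrightarrow\Top(n)/\rmO(n).
\]
This map is $n$--connected, because $\Top(i)/\rmO(i)\to\Top/\rmO$ is $(i+1)$--connected for $i\geqslant5$ by~\cite[Essay~V, \S5]{KS} and for $i=4$ by~\cite[Thm.~8.7A]{FQ}.
\end{proof}

\begin{theorem}\label{thm:circle}
For $n\geqslant5$, the weak homotopy type of $\Emb(\rmS^1,N)$ is independent of the smooth structure on $N$.
\end{theorem}

\begin{proof}
Let $\tau_0$ and $\tau_1$ be the tangent bundles of two smooth structures. The second structure gives a section of the $\Top(n)/\rmO(n)$--bundle associated with $\tau_0$. By Lemma~\ref{lem:cone}, this section deforms into the $H/\rmO(n)$--bundle. Thus, up to homotopy, both $\tau_0$ and $\tau_1$ refine the same reduction $P$ of the topological tangent bundle $\tau$ to the group $H$. Since $H'\subset\Top(n,1)$, we obtain factorizations
\[
V(\tau_i)\longrightarrow\rmS^1\times(P\times_HH/H')\longrightarrow V^t(\tau).
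\]
The first map is an equivalence by~\eqref{eq:poles}, and the second does not depend on $i$. So $\Mono(\tau_0)$ and $\Mono(\tau_1)$ are equivalent over $\Mono^t(\tau)$, and Theorem~\ref{thm:Lashof} applies.
\end{proof}

\section{Loop spaces}\label{sec:loops}

In this section we prove Theorem~\ref{B}, and we assume $n\geqslant4m+2$. If the fibration $\Mono(\tau N)\to\Map(M,N)$ had a section, it would split after looping. The Euler class of $N$ obstructs such a section, so we first replace $N$ by a sphere bundle over it.

Let $\tau$ be the topological tangent bundle of $N$, with its two vector bundle structures $\tau_0$ and $\tau_1$. Let $Y\to N$ be its fiberwise one-point compactification. Stereographic projection identifies $Y$ with the sphere bundle of $\tau_i\oplus\R$ for both values of $i$. The vertical topological tangent bundle $\zeta$ of $Y$ thus acquires two vector bundle structures $\zeta_0$ and $\zeta_1$. On the zero section $N\subset Y$, they restrict to the structures $\tau_0$ and $\tau_1$ on $\tau$. It follows that $\Mono(\tau_i)$ is the pullback of $\Mono(\zeta_i)$ along $\Mono^t(\tau)\to\Mono^t(\zeta)$. Theorem~\ref{thm:Lashof} now gives
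\begin{equation}\label{eq:Y}
\Emb(M,N_i)\simeq\Emb^t(M,N)\times^h_{\Mono^t(\zeta)}\Mono(\zeta_i).
\end{equation}

We regard $V(\zeta_i)$ and
\[
W=V(\zeta_0)\times^h_{V^t(\zeta)}V(\zeta_1)
\]
as fibrations over $M\times N$. A point of $V(\zeta_i)$ is an isometric injection of a fiber of $\tau M\oplus\R$ into a fiber of $\tau_i\oplus\R$. So the fiber of $V(\zeta_i)$ is $V_{n+1,m+1}$, which is $(q-1)$--connected. The map $W\to V(\zeta_0)$ is $(2q-3)$--connected, so the fibers of $W$ are $(q-1)$--connected as well.

\begin{lemma}\label{lem:section}
There is a map $W'\to W$ of fibrations over $M\times N$ such that the fibers of $W'$ are $(q-2)$--connected and their homotopy groups are $2$--primary torsion. If $\tau_0\oplus\R$ has $2m+1$ independent sections, one can take $W'=M\times N$.
\end{lemma}

\begin{proof}
The bundle $\tau M$ embeds in a trivial bundle of any rank $d\geqslant2m$. This gives a map over $M\times N$ from the bundle of $(d+1)$--frames in $\tau_0\oplus\R$ to $V(\zeta_0)$. Sections of $V(\zeta_0)$ lift to $W$, since $m+n\leqslant2q-3$. Taking $d=2m$ proves the second statement.

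In general, choose $d\in\{2m,2m+1\}$ with $n-d$ odd, and localize these fibrations fiberwise away from $2$~\cite{May}. The $\Z[\frac12]$--cohomology of $V_{n+1,d+1}$ is an exterior algebra on generators of degree at least $2(n-d)+1>n$, together with a generator of degree $n$ if $n$ is odd. So the localized bundle of frames has $(n-1)$--connected fibers and admits a section over $N$. As before, we get a section of $W[\frac12]$. Let $W'$ be the homotopy pullback of $W\to W[\frac12]$ along this section. Its fibers are homotopy fibers of localization maps of $(q-1)$--connected spaces, and so they have the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $J$ and $G$ be the spaces of sections of $W\to M$ and $W'\to M$. Then
\[
J=\Mono(\zeta_0)\times^h_{\Mono^t(\zeta)}\Mono(\zeta_1),
\]
and we have a map $G\to J$ of fibrations over $\Map(M,N)$. Induction over the cells of $M$ shows that the fibers $G_f$ and $J_f$ over $f$ are simply-connected, and that the homotopy groups of $G_f$ are $2$--primary torsion. Under the additional hypothesis of the theorem, $G_f$ is a point.

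Let $K_i$ be the fiber of $\Mono(\zeta_i)\to\Map(M,N)$ over $f$. Since $f^*\delta=0$ and $\Top(n)/\rmO(n)\to\Top/\rmO$ is $(n+1)$--connected, the topological isomorphism $f^*\tau_0\cong f^*\tau_1$ is isotopic to a linear one. Such an isotopy gives a map $K_0\to J_f$ whose projections to $K_0$ and to $K_1$ are both equivalences.

By Corollary~\ref{cor:range}, the two components $\Emb(M,N_i)_f$ map to the same component of $\Emb^t(M,N)$. We choose basepoints in them and a path between their images. This determines a basepoint of $J$, which we may take to lie over $f$. As $J_f$ is connected, we may deform the maps $K_0\to J_f$ and $G\to J$, over $\Map(M,N)$, into based maps. Multiplication of loops now defines a map
\[
S=\Omega K_0\times\Omega G\longrightarrow\Omega J.
\]
For each $i$, the square
\[
\xymatrix{
S\ar[r]\ar[d]&\Omega\Mono(\zeta_i)\ar[d]\\
\Omega G\ar[r]&\Omega\Map(M,N)
}
\]
is a homotopy pullback. Indeed, the map between the vertical fibers is the equivalence $\Omega K_0\to\Omega K_i$, followed by a translation. The homotopy fibers of the top map are therefore equivalent to $\Omega G_f$.

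The two maps from $S$ to $\Omega\Mono^t(\zeta)$ are homotopic, by the definition of $J$. Hence~\eqref{eq:Y} gives a diagram
\[
\Omega\Emb(M,N_0)\longleftarrow
\Omega\Emb^t(M,N)\times^h_{\Omega\Mono^t(\zeta)}S
\longrightarrow\Omega\Emb(M,N_1)
\]
in which both maps have homotopy fibers $\Omega G_f$. This proves the statement about loop spaces, and the statement about $\pi_t$ for $t\geqslant3$. The case $t=2$ is covered by Corollary~\ref{cor:range}.
\end{proof}

\section{Exotic manifolds}\label{sec:manifolds}

We now turn to Theorem~\ref{C}. In this section we construct the manifolds $N_0$ and $N_1$ and record some coarse information about their embedding spaces.

\begin{notation}
Fix an odd number $r=2h+1\geqslant3$ and a prime $p\geqslant2r+1$ that divides $2^r-1$. Put
\[
k=(p-r)/2>h,\qquad w=h+k=(p-1)/2.
\]
From now on $n$ is large compared with $p$, and we put
\[
T=\lfloor(n-1)/2\rfloor,\qquad j=4T-1,\qquad s=T-h,\qquad l=n-2s.
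\]
Thus $(j,l)=(2n-3,r)$ for odd $n$, and $(j,l)=(2n-5,r+1)$ for even $n$. In both cases $j+4k=4s+2p-3$.
\end{notation}

We impose three conditions on $M$.
\begin{enumerate}
\item[(H1)] We have $2\leqslant m\leqslant4k-4$.
\item[(H2)] Either $m\geqslant l$, or $m=l-1$ and $M$ is orientable.
\item[(H3)] The manifold $M$ embeds in $\R^d$, where $d=p-1$ for odd $n$ and $d=p$ for even $n$. If $n\equiv1\bmod2p$, we also allow $d=p+1$.
\end{enumerate}
The case to keep in mind is an orientable surface, with $n$ odd, $r=l=3$, $p=7$ and $k=2$.

Let $X=\rmS^{4k-1}\cup_pe^{4k}$, and let $\alpha$ be the stable vector bundle on $X$ pulled back from a generator of $\pi_{4k}\mathrm{BO}$. The Pontryagin class of that generator is $\pm(2k-1)!$ or twice that. Since $2k-1<p$, we have $p_k(\alpha)\ne0$ in $\rmH^{4k}(X;\F_p)$. On the other hand $2k-1=p-1-r$, so $p$ divides $2^{2k-1}-1$. Milnor showed that, for such a prime, $\alpha$ is stably trivial as a topological bundle~\cite[\S\S8--9]{Milnor}. Hence $\alpha$ lifts to a map $X\to\Top/\rmO$.

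For $g\geqslant2$, let $X_g$ be the wedge of $g$ copies of $X$. Put $b=16k$ and $a=n-b$. Let $U$ be a smooth regular neighborhood of $X_g$ in $\R^{b+1}$, and define
\[
N_0=\partial U\times\rmS^a.
\]
This manifold is stably parallelizable. The map $N_0\to U\simeq X_g$ is $12k$--connected by general position, so $N_0$ is $(4k-2)$--connected. Poincar\'e duality for $U$ shows that $\partial U$ is a rational homology sphere, and that its mod $p$ cohomology lies in the degrees
\begin{equation}\label{eq:degrees}
0,\quad4k-1,\quad4k,\quad b-4k,\quad b-4k+1,\quad b.
\end{equation}
Let $\lambda\colon N_0\to X$ be the projection to the first wedge summand. By smoothing theory~\cite[Essay~IV]{KS}, the composite $N_0\to X\to\Top/\rmO$ is the difference class of a second smooth structure $N_1$. The stable tangent bundle of $N_1$ is $\pm\lambda^*\alpha$. We abbreviate
\[
E_i=\Emb(M,N_i).
\]
The number $g$ will be chosen last. None of our requirements on the size of $n$ involves it.

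\begin{lemma}\label{lem:Moore}
The spaces $E_i$ are simply-connected, and evaluation at a point gives isomorphisms
\[
[X,E_i]\cong[X,N_i]\cong\F_p^g.
\]
The self-homeomorphisms of $E_0$ act transitively on the hyperplanes in $[X,E_0]$.
\end{lemma}

\begin{proof}
The map $E_i\to\Map(M,N_i)$ is $(n-2m-1)$--connected, and its target is simply-connected by~(H1). The groups $\pi_tN_i=\pi_tX_g$ vanish for $4k\leqslant t\leqslant8k-4$, because they are stable and the positive stable stems have no $p$--torsion below degree $2p-3>4k$. This gives $[X,N_i]\cong\pi_{4k-1}X_g=\F_p^g$. It also gives $[\Sigma^tX,N_i]=0$ for $1\leqslant t\leqslant m$, and hence $[X\wedge M,N_i]=0$. The evaluation map $\Map(M,N_i)\to N_i$ has a section, so the first statement follows.

As $X$ is a suspension, every elementary matrix is induced by a self-equivalence of $X_g$. Thickenings of a finite complex, of more than twice its dimension, are classified by their stable tangent bundles~\cite[\S5]{Wall}. Since $U$ is parallelizable, each of these self-equivalences is therefore homotopic to a diffeomorphism of $U$. The resulting diffeomorphisms of $N_0$ act on $E_0$, and they realize all of $\mathrm{SL}_g(\F_p)$ on $[X,E_0]$.
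\end{proof}

\begin{lemma}\label{lem:rank}
The dimension of $\pi_jE_0\otimes\mathbb Q$ has a finite upper bound that does not depend on $g$.
\end{lemma}

\begin{proof}
Call a quantity bounded if it has such a bound. If the total rational Betti number of a simply-connected space is bounded, then so is the rank of each of its homotopy groups. Indeed, rational homotopy injects into loop space homology, which is a subquotient of the tensor algebra on the desuspended reduced homology. Now $N_0$ has the rational homology of $\rmS^b\times\rmS^a$. So the observation applies to the bundle of $m$--frames of $N_0$. By the Fadell--Neuwirth fibrations, it also applies to each ordered configuration space of $N_0$.

By~\cite{GW,GK}, the group $\pi_jE_0$ agrees with $\pi_j$ of a stage of the Goodwillie--Weiss tower whose index depends only on $m$ and $n$. The first stage is a section space over $M$, with fiber the bundle of $m$--frames of $N_0$. For $\kappa\geqslant2$, the $\kappa$--th layer is a relative section space over a finite CW pair that depends only on $M$ and $\kappa$. Its fiber is the total homotopy fiber of the cube of configuration spaces $\Emb(A,N_0)$, for $A\subseteq\{1,\dots,\kappa\}$~\cite[\S9]{Weiss}. Each homotopy group of each of these fibers has bounded rank. The lemma follows by induction over the cells and over the layers.
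\end{proof}

\section{Squares of Euler classes}\label{sec:euler}

In this section we define a cohomology class $x$ on $E_1$. We show that it is non-zero mod $p$ on a sphere, and that its product with the Pontryagin class of $N_1$ vanishes on every family parametrized by $X\times\rmS^j$. We write $p_k$ for $p_k(N_1)$ and for its pullbacks, and we treat maps as pairs by means of mapping cylinders.

Let $V\to N_1$ be the bundle of $(l-1)$--frames. Orthogonal complements give a map of pairs
\[
(N_1,V)\longrightarrow(\BSO(n),\BSO(2s+1)).
\]
With coefficients in $\Z_{(p)}$ or $\F_p$, the cohomology of each $\BSO(t)$ lies in even degrees. For $i>s$, the universal class $p_i$ therefore has a unique lift $\bar p_i$ to the relative cohomology of the right-hand pair. As $j>n$, the pullback of $\bar p_T$ is the coboundary of a unique class
\[
x\in\rmH^j(V;\Z_{(p)}).
\]
Fix $l-1$ independent tangent vectors at a point of $M$, which is possible by~(H2). Differentiation along them gives a map $E_1\to V$. We write $x$ for all pullbacks of this class, too. Evaluating it on spheres defines a homomorphism
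\[
\varphi\colon\pi_jE_1\longrightarrow\Z_{(p)}.
\]

We will need the Steenrod operation $\rmP^1$ on Pontryagin classes. Write these as the elementary symmetric functions of variables $z_\nu$ of degree $4$, and let $\sigma_t=\sum_\nu z_\nu^t$. We have $\rmP^1z_\nu=2z_\nu^{w+1}$. So $\rmP^1p_t$ is twice the monomial symmetric function of type $(w+1,1^{t-1})$, and the usual telescoping sum gives
\begin{equation}\label{eq:Wu}
\rmP^1p_t=2\sum_{i=0}^{w-1}(-1)^i\sigma_{w-i}\,p_{t+i}+2(-1)^w(t+w)\,p_{t+w}.
\end{equation}

By~(H3), we can place $M$ in a small ball in $\R^d$, with the chosen point at the origin and the chosen vectors along the first axes. Composition with linear isometries and with the exponential map at a point of $N_1$ gives a map $V_{n,d}\to E_1$.

\begin{lemma}\label{lem:sphere}
There is an element $y\in\pi_jE_1$, in the image of $\pi_jV_{n,d}$, such that $\varphi(y)$ is a unit.
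\end{lemma}

\begin{proof}
The number $n-d$ is odd. The space $V_{n,d}$ equals or contains $F=\mathrm{SO}(2T+1)/\mathrm{SO}(n-d)$. The $\Z_{(p)}$--cohomology of $F$ is an exterior algebra on classes $x_i$ of degree $4i-1$ that transgress to $p_i$, for $(n-d)/2<i\leqslant T$. By construction $x$ restricts to $\pm x_T$. It is therefore enough to see that the $p$--local Hurewicz map of $F$ is onto in degree $j$. This degree lies in the $p$--local stable range of $F$.

If $d\leqslant p$, then the lowest generator has degree $j-(2p-6)$. The Atiyah--Hirzebruch spectral sequence for $p$--local stable homotopy then has no differential leaving $\rmH_j(F)$. If $d=p+1$, then the lowest generator is $x_{T-w}$, of degree $j-(2p-2)$, and the only possible differential is dual to $\rmP^1$. By~\eqref{eq:Wu} we have $\rmP^1x_{T-w}=\pm2Tx_T$. This is zero, since $p$ divides $T$ in this case.
\end{proof}

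Let $R$ be the Postnikov truncation of the $p$--local sphere spectrum in degrees at most $2p-3$. It is a commutative ring spectrum, and there is a cofiber sequence
\[
R\longrightarrow\rmH\Z_{(p)}\xrightarrow{\ \rmP^1\ }\Sigma^{2p-2}\rmH\F_p.
\]
In particular, for a finite complex or pair $Z$,
\begin{equation}\label{eq:vanish}
\rmH^t(Z;\F_p)=0=\rmH^{t+2p-3}(Z;\F_p)\quad\text{implies}\quad R^t(Z)=0.
\end{equation}
The bundle $\alpha$ is $R$--orientable, as the obstruction lies in $\rmH^{2p-2}(X;\F_p)=0$. Hence $\tau N_1$ is $R$--orientable.

\begin{lemma}\label{lem:square}
Let $Z$ be a finite complex with $\rmH^{4s-1}(Z;\Z_{(p)})=0$, together with a map to the bundle of $l$--frames of $N_1$. Let $\eta$ be the orthogonal complement of the frames, and let $e\in R^{2s}(Z)$ be its Euler class. If $e^2=0$, then $p_k\,x=0$ in $\rmH^{j+4k}(Z;\F_p)$.
\end{lemma}

\begin{proof}
Let $\xi$ be the universal bundle over $\BSO(n)$. For a space or pair over $\BSO(n)$, let $\Th(-)$ be the Thom spectrum of $-2\xi$, shifted so that its Thom class $\mu$ has degree $0$. The Euler class of twice the universal bundle over $\BSO(2s)$, taken in stable cohomotopy, gives a map $\varepsilon\colon\Th(\BSO(2s))\to\Sigma^{4s}R$. Its image in ordinary cohomology is $p_s\mu$. We can therefore complete the left square below to a map of cofiber sequences:
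\[
\xymatrix{
\Th(\BSO(2s))\ar[r]\ar[d]_{\varepsilon}&\Th(\BSO(n))\ar[r]\ar[d]_{p_s\mu}&\Th(\BSO(n),\BSO(2s))\ar[d]^{\beta}\\
\Sigma^{4s}R\ar[r]&\Sigma^{4s}\rmH\Z_{(p)}\ar[r]^-{\rmP^1}&\Sigma^{4s+2p-2}\rmH\F_p.
}
\]
The relative class $\beta$ lifts $\rmP^1(p_s\mu)$. This determines it, since $\BSO(2s)$ has no mod $p$ cohomology in odd degrees. We have $\rmP^1\mu=-2\sigma_w\mu$, which cancels the term $i=0$ of~\eqref{eq:Wu}. Also $p_{s+w}=p_{T+k}$ vanishes on $\BSO(n)$. Consequently
\[
\beta=2\sum_{i=1}^{w-1}(-1)^i\sigma_{w-i}\,\bar p_{s+i}\,\mu.
\]
Now pull back along $(N_1,Z)\to(\BSO(n),\BSO(2s))$. The stable tangent bundle of $N_1$ comes from $\rmS^{4k}$. So on $N_1$ we have $\sigma_k=\pm kp_k$, and $\sigma_t=0$ for all other $t>0$. Only the term $i=h$ survives, and $\beta$ pulls back to $\pm2k\,p_k\bar p_T\mu$.

Under the Thom isomorphism in $R$--cohomology, the pullback of $\varepsilon$ to $\Th(Z)$ corresponds to $e^2$. If this is zero, then the pullback of $\beta$ maps to zero in $R^{4s+1}(\Th(N_1,Z))$. It is then obtained by applying $\rmP^1$ to an element of
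\[
\rmH^{4s}(\Th(N_1,Z);\Z_{(p)})\cong\rmH^{4s-1}(Z;\Z_{(p)})=0,
\]
where we have used $n<4s-1$. As $2k$ is prime to $p$, we conclude that $p_k\bar p_T=0$ in the mod $p$ cohomology of $(N_1,Z)$. Up to sign this class is the coboundary of $p_kx$, and the coboundary is injective in degrees above $n$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $B=X\times\rmS^j$. For every map $B\to E_1$, we have $p_k\,x=0$ in $\rmH^{j+4k}(B;\F_p)$.
\end{proposition}

\begin{proof}
The space $B$ has no cohomology in degrees strictly between $4k$ and $j$. Suppose first that $m\geqslant l$. Differentiation along one more tangent vector lifts $B\to V$ to the bundle of $l$--frames. We have $\rmH^{4s-1}(B;\Z_{(p)})=0$, and $R^{2s}(B)=0$ by~\eqref{eq:vanish}. So Lemma~\ref{lem:square} applies with $Z=B$.

Now suppose that $m=l-1$ and that $M$ is orientable. Then $q=2s+1$ and $m\leqslant2h+1$. The family embeds $B\times M$ into $Q=B\times N_1$, over $B$, with orientable normal bundle. Let $D$ be a closed fiberwise tubular neighborhood, and let $C$ be the closure of its complement. Let $Z\subset C\cap D$ be the normal sphere bundle over $B\times\{*\}$, where $*$ is the chosen point of $M$. A normal vector completes the $l-1$ tangent vectors to an $l$--frame. So $Z$ maps to the bundle of $l$--frames, and it carries an Euler class $e\in R^{2s}(Z)$. We show in three steps that $e^2=0$.

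We will apply~\eqref{eq:vanish} repeatedly, with the following information. The space $D\simeq B\times M$ has no cohomology in degrees strictly between $4k+m$ and $j$. The space $Q$ has none strictly between $4k+n$ and $j$. Moreover $2p-3\leqslant8k-5$ and $j\geqslant2n-5$.

(Step 1) \emph{There is a class $\theta\in R^{2s}(C)$ that restricts to a generator on a fiber $\rmS^{2s}$ of $Z$.}

By the K\"unneth theorem, $\rmH^q(Q;\F_p)=\rmH^{b-m}(X\times\partial U;\F_p)$. By~\eqref{eq:degrees}, the space $X\times\partial U$ has no mod $p$ cohomology strictly between $b-4k+1$ and $b-1$. So this group vanishes by~(H1), and hence $\rmH^q(Q;\Z_{(p)})=0$. The Thom class in $\rmH^q(Q,C;\Z_{(p)})$ is therefore the coboundary of a class in $\rmH^{2s}(C;\Z_{(p)})$, and that class restricts to a generator on a normal sphere. The obstruction to lifting it to $R$ lies in $\rmH^{2s+2p-2}(C;\F_p)$. We have
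\[
2s+2p-2=n+4k+(4h-m-1)\geqslant n+4k,
\]
and this degree is less than $j$. By isotopy extension, $C\to B$ is a fiber bundle. Its fiber is a connected $n$--manifold with non-empty boundary, which has no cohomology in degrees $\geqslant n$. The Serre spectral sequence shows that the obstruction group is zero.

(Step 2) \emph{The class $\theta^2$ vanishes on $C\cap D$.}

The cohomology of $(Q,C)$ is that of $B\times M$, shifted up by $2s+1$. So $R^{4s+1}(Q,C)=0$, and $\theta^2$ extends to a class $\omega\in R^{4s}(Q)$. Let $u\in R^a(Q)$ be pulled back from the reduced generator on the factor $\rmS^a$ of $N_1$. This uses only the topological product structure. Since $R^a(D)=0$, the class $u$ lifts to a class
\[
\bar u\in R^a(Q,D)\cong R^a(C,C\cap D).
\]
The product $\theta\bar u$ lies in $R^{a+2s}(Q,D)$. Here $a+2s=2n-16k-m-1$, so that $a+2s>4k+n+1$ and $a+2s+2p-3<j$. Hence this group is zero. It follows that $\omega\bar u=\theta^2\bar u=0$, and so $\omega u=0$ in $R^*(Q)$. Now $R^*(Q)$ is free over $R^*(B\times\partial U)$ on $1$ and $u$, with $u^2=0$. Thus $\omega$ is a multiple of $u$. Since $u$ vanishes on $D$, so does $\omega$.

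(Step 3) \emph{We have $e^2=0$.}

The cohomology of the sphere bundle $Z$ lies in degrees at most $4k$, in the interval $[2s,2s+4k]$, and in degrees at least $j$. Since $2p-3>4k$, both of the maps
\[
R^{2s}(Z)\longrightarrow\rmH^{2s}(Z;\Z_{(p)})\longrightarrow\rmH^{2s}(\rmS^{2s};\Z_{(p)})
\]
are injective. So $e$ is a multiple of $\theta|_Z$, and Step~2 gives $e^2=0$.

The same list of degrees shows that $\rmH^{4s-1}(Z;\Z_{(p)})=0$. By Lemma~\ref{lem:square}, the class $p_kx$ vanishes on $Z$. Finally $\rmH^{2s+1}(B;\F_p)=0$, so the Gysin sequence shows that $\rmH^*(B;\F_p)\to\rmH^*(Z;\F_p)$ is injective.
\end{proof}

\section{Detecting smooth structures}\label{sec:detect}

An abstract equivalence between $E_0$ and $E_1$ need not respect the maps to the bundles of frames. In this section we extract from Proposition~\ref{prop:obstruction} a property that refers to the homotopy type alone.

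Let $E$ be a simply-connected space with $[X,E]\cong\F_p^g$. Say that $\iota\in[X,E]$ and $y\in\pi_jE$ \emph{commute} if the map $\iota\vee y$ extends over $X\times\rmS^j$, that is, if their Whitehead product vanishes. Call a hyperplane $L\subset[X,E]$ \emph{distinguished} if there are an element $y_L\in\pi_jE$ and a homomorphism $\varphi_L\colon\pi_jE\to\Z_{(p)}$ such that
\begin{enumerate}
\item[(a)] $\varphi_L(y_L)$ is a unit, and $y_L$ commutes with every element of $L$;
\item[(b)] if $y\in\pi_jE$ commutes with some element outside $L$, then $p$ divides $\varphi_L(y)$.
\end{enumerate}
As $X\times\rmS^j$ has dimension $j+4k$, the existence of a distinguished hyperplane depends only on the $(j+4k-1)$--type of $E$.

\begin{lemma}\label{lem:count}
The number of distinguished hyperplanes is at most the dimension of $\pi_jE\otimes\mathbb Q$.
\end{lemma}

\begin{proof}
If $L\ne L'$ are distinguished, then $y_{L'}$ commutes with an element of $L'\setminus L$, so $p$ divides $\varphi_L(y_{L'})$. Modulo $p$, the matrix $(\varphi_L(y_{L'}))$ is thus diagonal and invertible. Its determinant is non-zero, and so the elements $y_L$ are linearly independent over $\mathbb Q$.
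\end{proof}

\begin{theorem}\label{thm:detect}
Assume {\rm(H1)--(H3)}, and let $n$ be large compared with $p$. For all sufficiently large $g$, the spaces $E_0$ and $E_1$ have different $(2n+4k-4)$--types.
\end{theorem}

\begin{proof}
If $E_0$ has a distinguished hyperplane, then all $(p^g-1)/(p-1)$ hyperplanes are distinguished, by Lemma~\ref{lem:Moore}. For large $g$, this contradicts Lemmas~\ref{lem:rank} and~\ref{lem:count}. Since $j+4k-1\leqslant2n+4k-4$, it remains to find a distinguished hyperplane for $E_1$.

Identify $[X,E_1]$ with $[X,N_1]$, and let $L$ be the kernel of $\lambda_*\colon[X,N_1]\to[X,X]=\F_p$. Equivalently, $L$ consists of those $\iota$ with $\iota^*p_k=0$. Take $\varphi_L=\varphi$, and let $y_L$ be the element of Lemma~\ref{lem:sphere}.

For $\iota\in L$, the bundle $\iota^*\tau N_1$ is stably trivial, and hence trivial. Choose a trivialization that extends the given one at the basepoint. Together with the exponential map, it defines a map $X\times V_{n,d}\to E_1$. This restricts to $\iota$ on $X$, by Lemma~\ref{lem:Moore}, and to the map of Lemma~\ref{lem:sphere} on $V_{n,d}$. So $y_L$ commutes with $\iota$, which proves~(a).

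If $y$ commutes with $\iota\notin L$, we obtain a map $X\times\rmS^j\to E_1$. It pulls $p_kx$ back to $\varphi(y)\cdot(\iota^*p_k\times[\rmS^j])$. This class is zero by Proposition~\ref{prop:obstruction}, while $\iota^*p_k\ne0$. This proves~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The manifolds $N_0$ and $N_1$ are homeomorphic and $6$--connected, and the spaces $E_i$ are simply-connected. Their loop spaces are equivalent by Theorem~\ref{B}, as $N_0$ is stably parallelizable. By Theorem~\ref{thm:detect}, we only have to choose $r$ and $p$ so that (H1)--(H3) hold.

Every $M$ embeds in $\R^{2m}$ by Whitney's theorem, and every orientable closed $4$--manifold embeds in $\R^7$~\cite{Fang}. For $m\leqslant5$ the following choices therefore work.
\begin{center}
\begin{tabular}{llcc}
source&$n$&$(r,p,k)$&$(l,d)$\\\hline
orientable surface, or $m=3$&odd&$(3,7,2)$&$(3,6)$\\
orientable with $m=3,4$&even&$(3,7,2)$&$(4,7)$\\
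$m=4$&$1\bmod14$&$(3,7,2)$&$(3,8)$\\
orientable with $m=4$, or $m=5$&odd&$(5,31,13)$&$(5,30)$\\
orientable with $m=5$&even&$(5,31,13)$&$(6,31)$
\end{tabular}
\end{center}
For $m\leqslant3$ we have $k=2$, and so $c=4k-4=4$.

For $m\geqslant6$, let $r$ be the largest number with $r\equiv1\bmod4$ and $r\leqslant m-1$. Then $r\geqslant5$ and $r\geqslant m-4$, and (H2) holds for all $n$. By Zsigmondy's theorem~\cite{Zsigmondy}, there is a prime $p$ modulo which $2$ has order exactly $r$. Then $p\equiv1\bmod2r$. As its order is odd, $2$ is a square modulo $p$, so $p\equiv\pm1\bmod8$. This excludes $p=2r+1$ and $p=4r+1$. Hence $p\geqslant6r+1\geqslant2m+1$, which gives~(H3). Finally $4k-4=2p-2r-4\geqslant10r-2\geqslant m$, which gives~(H1).
\end{proof}

Our results leave several cases undecided. We do not know whether spaces of knotted non-orientable surfaces can detect a smooth structure in high codimension. Step~1 in the proof of Proposition~\ref{prop:obstruction} needs a Thom class at an odd prime, and for these surfaces there is none. Theorem~\ref{C} also does not cover orientable surfaces in even-dimensional targets, nor all values of $n$ for non-orientable sources of dimension $3$, $4$ or $5$. We have not determined the exact value of $\rho(M,n)-2n$. Lastly, we do not know whether Theorem~\ref{B} holds at the prime $2$ without a hypothesis on the tangent bundle.

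\end{document}
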